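\documentclass{amsart}

\usepackage{amssymb,mathtools,enumerate}
\usepackage[hmargin=2.75cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\Top}{\mr{TOP}}
\newcommand{\Diff}{\mr{DIFF}}
\newcommand{\Kalg}{K^{\mr{alg}}_\circ}
\newcommand{\hq}{/\!\!/}
\newcommand{\IE}{\textbf{IE}}
\newcommand{\TT}{\textbf{TT}}
\newcommand{\DT}{\textbf{DT}}
\newcommand{\HE}{\textbf{HE}}
\newcommand{\FM}{\textbf{FM}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
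\newtheorem{remark}[theorem]{Remark}

\title{Homological stability for homeomorphisms of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the homeomorphism groups of compact 1-connected topological 4-manifolds with non-empty boundary satisfy homological stability under connected sum with $S^2\times S^2$. This was the one even dimension in which the question was open, and the corresponding statement for diffeomorphisms is false. We extend the result to virtually polycyclic fundamental groups and to homeomorphisms with the discrete topology.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Homological stability for diffeomorphism groups of 1-connected manifolds of dimension $2n\geq 6$ is a theorem of Galatius and Randal-Williams \cite{grw1}, and Kupers \cite{kupers} carried their argument over to homeomorphism groups. For surfaces both statements are forms of Harer's theorem \cite{harer}. This leaves dimension $4$, where the Whitney trick is not available. For diffeomorphisms the restriction is necessary: Konno and Lin \cite{konnolin} showed that stability fails in every positive degree. Their unstable classes die upon passing to homeomorphisms, and for homeomorphism groups the question has remained open, as recorded in Konno's recent survey \cite{konno}. In this paper we answer it affirmatively.

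It is not enough to substitute Freedman's disc embedding theorem for the Whitney trick. The high-dimensional argument repeatedly embeds a copy of $S^n\vee S^n$ in the complement of an unbounded number of earlier copies, which intersect each other and whose homology classes satisfy arbitrary relations. In dimension $4$ one has no control over the fundamental group of such a complement. We arrange the argument so that at each step one removes only a family of disjoint copies and one further copy algebraically orthogonal to them. After finger moves this does not change the fundamental group, and we can argue by induction over open subsets of the manifold.

\subsection{The results}
For a compact manifold $M$, write $\Top_\partial(M)$ for the group of homeomorphisms restricting to the identity on $\partial M$, with the compact-open topology. If $M$ is a connected 4-manifold with non-empty boundary, we model $M\#(S^2\times S^2)$ by gluing to $M$ the connected sum of $\partial M\times[0,1]$ and $S^2\times S^2$, formed in any one component. Extension by the identity gives the \emph{stabilization map}
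\[t\colon \Top_\partial(M)\to\Top_\partial(M\#(S^2\times S^2)).\]
We abbreviate $M\#_g(S^2\times S^2)$ to $M_{\#g}$, and $(D^4)_{\#g}$ to $W_{g,1}$.

\begin{atheorem}\label{thm.main}
Let $M$ be a compact 1-connected topological 4-manifold with non-empty boundary. Then
\[t_*\colon H_*(B\Top_\partial(M_{\#g}))\to H_*(B\Top_\partial(M_{\#g+1}))\]
is an isomorphism for $*\leq\frac{g-2}{2}$ and a surjection for $*\leq\frac{g}{2}$.
\end{atheorem}

Theorem A of \cite{kupers} has the bounds $\frac{g-3}{2}$ and $\frac{g-1}{2}$, for $2n\geq 6$ and spherical boundary. That theorem therefore holds in dimension $4$ as well, with a slightly better range and for any boundary. Earlier results in dimension $4$ concern low degrees. For $\partial M=S^3$ the group $H_1$ is determined by the intersection form, through the computation of the mapping class group by Freedman, Perron and Quinn \cite{freedman,perron,quinnisotopy}. The cancellation theorems of \cite{hk,cs} can be regarded as stability in degree $0$.

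\begin{remark}
The bound $\frac g2$ cannot be raised to $\frac{g+1}{2}$. Every isometry of $H_2(W_{2,1})$ is induced by a homeomorphism fixing the boundary \cite{freedman}. Reduction modulo $2$ maps the group of isometries onto $O_4^+(\bF_2)\cong\Sigma_3\wr\bZ/2$, whose abelianization is $(\bZ/2)^2$, while the four isometries of $H_2(W_{1,1})$ have image of order $2$. So $t_*$ is not surjective on $H_1$ for $M=D^4$ and $g=1$. We do not know whether the slope $\frac12$ is optimal. For diffeomorphisms of $D^{2n}\#_g(S^n\times S^n)$ with $n\geq3$ odd it has been improved by Sierra \cite{sierra}.
\end{remark}

Simple connectivity is not essential. Theorem \ref{thm.ext} proves stability for all virtually polycyclic fundamental groups, with the range that Friedrich \cite{friedrich} obtained for diffeomorphisms in dimensions $2n\geq6$. Corollary \ref{cor.disc} treats homeomorphisms with the discrete topology, and Corollary \ref{cor.spin} treats connected sum with any closed 1-connected spin 4-manifold.

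\subsection{The stable homology}
Kupers conjectured that the stable homology of homeomorphism groups is that of the infinite loop space of a Thom spectrum. We do not prove this in dimension $4$, which is also the dimension excluded by Gomez Lopez and Kupers in their computation of the topological cobordism category \cite{glk}. We do obtain a lower bound: by Corollary \ref{cor.kappa}, the Miller--Morita--Mumford classes of the Euler class and the first Pontryagin class satisfy no relations in $H^*(B\Top_\partial(W_{g,1});\bQ)$ in degrees $*\leq\frac g2$.

\subsection{Outline of the paper}
Section \ref{sec.proof} contains the proof of Theorem \ref{thm.main}, Section \ref{sec.input} states the results on topological 4-manifolds that it uses, and Section \ref{sec.ext} gives the extensions and applications.

The resolution, its spectral sequence, the algebraic connectivity argument and the passage from discrete to topologized cores are adapted from \cite{grw1,kupers}. Germs of cores were used by Nariman \cite{nariman}. The new step is Section \ref{sec.lift}. It combines Casson's method of killing a perfect fundamental group by finger moves \cite{casson} with a variant of the nerve theorem of Mirzaii and van der Kallen \cite{mvdk}.

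\section{The stability argument for topological 4-manifolds}\label{sec.proof}

Throughout this section $W$ is a compact connected topological 4-manifold with non-empty boundary, whose fundamental group $\pi$ is good in the sense of \cite{fq}. For Theorem \ref{thm.main} the reader may take $\pi$ to be trivial. We use five facts, stated precisely in Section \ref{sec.input}. Only \HE\ fails in the smooth category.

\begin{description}
\item[IE] \emph{Isotopy extension} in families, Theorem \ref{thm.ie}.
\item[TT] \emph{Topological transversality}, Theorem \ref{thm.tt} and Corollary \ref{cor.tt}.
\item[DT] The \emph{disc theorem}, Theorem \ref{thm.dt}: embedded 4-discs are unique up to isotopy and orientation.
\item[HE] The \emph{hyperbolic embedding theorem}, Theorem \ref{thm.he}: a hyperbolic plane in $\pi_2$ is realized by a connected summand $S^2\times S^2$.
\item[FM] The \emph{finger move lemma}, Lemma \ref{lem.fm}: a finger move makes two meridians commute.
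\end{description}

The first subsection introduces cores and quadratic modules. The second deduces stability from the high connectivity of a semisimplicial resolution, and the third proves this connectivity. As usual, $(-1)$-connected means non-empty, and $n$-connectedness is no condition for $n\leq-2$.

\subsection{Cores and quadratic modules}

Let $\bR^4_+=\bR^3\times[0,\infty)$, with standard basis vectors $\be_i$. Fix a \emph{chart}, that is, an open embedding $\bR^4_+\subset W$, and let $\ell=(0,\infty)\cdot\be_1\subset\partial W$. The chart is contractible. It serves as our base point and provides a local orientation there.

Let $D\subset\bR^4_+$ be the closed ball of radius $\frac14$ about $\be_4$, and let $P=\bR^4_+\#(S^2\times S^2)$ be obtained by replacing $D$ by $W_{1,1}$, compatibly with orientations. The complement of $S^2\vee S^2$ in $W_{1,1}$ is a collar $S^3\times[0,1)$. Let $C\subset P$ be the union of $S^2\vee S^2$ and an arc which runs vertically from $0$ to $\partial D$ and then along a collar line to the wedge point.

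\begin{definition}
A \emph{core} in $W$ at \emph{position} $a>0$ is a germ near $C$ of an open embedding $c$ of a neighborhood of $C$ into $W$, such that $c(x)=x+a\be_1$ for $x$ near $0$. We also write $c$ for the compact set $c(C)$. It meets $\partial W$ only in the point $a\be_1$.
\end{definition}

There is a homeomorphism $P/C\cong\bR^4_+$ which is the identity on the boundary and outside a compact set. The preimages of the closed half-balls about $0$ form a neighborhood basis of $C$. Each is homeomorphic to $W_{1,1}$ and has a 3-disc as its frontier. We call their images under $c$ the \emph{standard neighborhoods} of $c$. If $\sigma$ is a finite set of disjoint cores, collapsing each of them to a point gives a compact manifold $W/\sigma$ with the same boundary as $W$.

Give $R=\bZ[\pi]$ the involution $\bar\gamma=w_1(\gamma)\gamma^{-1}$. A \emph{quadratic module} is an $R$-module $Q$ with a hermitian form $\lambda$, possibly degenerate, and a quadratic refinement $\mu\colon Q\to R/\{r-\bar r\}$. For trivial $\pi$ this is an abelian group with an even symmetric form, and $\mu(x)=\frac12\lambda(x,x)$. A \emph{hyperbolic pair} is a pair $(e,f)$ with $\lambda(e,f)=1$, $\lambda(e,e)=\lambda(f,f)=0$ and $\mu(e)=\mu(f)=0$. It spans an orthogonal summand, the hyperbolic module $H$.

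Let $I(W)\subset\pi_2(W)$ be the kernel of $w_2$. Its elements are represented by generic immersions with trivial normal bundle, and the intersection and self-intersection numbers of such representatives make $I(W)$ a quadratic module \cite[Section 1.7]{fq}, \cite[Section 1.3]{prt}. The two spheres of a core $c$, joined to the base point by its arc, form a hyperbolic pair $[c]$ in $I(W)$. Disjoint cores give orthogonal pairs. For a set $\sigma$ of cores or of hyperbolic pairs, $\sigma^\perp$ denotes the orthogonal complement of the corresponding classes.

\begin{lemma}\label{lem.complement}
Let $\sigma$ be a finite set of disjoint cores in a connected open subset $U\subset W$. Then $U\setminus\sigma\to U$ is an isomorphism on $\pi_1$, and identifies $\pi_2(U\setminus\sigma)$ with the orthogonal complement of the spheres of $\sigma$ in $\pi_2(U)$. The same holds for the complement of disjoint standard neighborhoods. In particular $\pi_1(W/\sigma)\cong\pi$ and $I(W/\sigma)\cong\sigma^\perp\subset I(W)$.
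\end{lemma}

\begin{proof}
A standard neighborhood of a core $c$ is attached to the rest of $U$ along a 3-disc, and its complement is homotopy equivalent to $U\setminus c$. Hence $U\simeq(U\setminus c)\vee S^2\vee S^2$, and $\pi_2(U)$ is the orthogonal sum of $\pi_2(U\setminus c)$ and the hyperbolic module spanned by the two spheres. Now use induction. For the last claim, note that $W\setminus\sigma$ is $W/\sigma$ with finitely many boundary points removed.
\end{proof}

\begin{definition}\label{def.depth}
The simplicial complex $\Kalg(Q)$ has the hyperbolic pairs in $Q$ as vertices, and the finite non-empty sets of pairwise orthogonal pairs as simplices. We say that $Q$ has \emph{depth $\geq d$} if $\Kalg(Q)$ is $\lfloor\frac d2\rfloor$-connected and the link of each $p$-simplex is $\lfloor\frac{d-p-1}{2}\rfloor$-connected.
\end{definition}

The link of a $p$-simplex $\tau$ is $\Kalg(Q\cap\tau^\perp)$. So if $Q$ has depth $\geq d$, then $Q\cap\tau^\perp$ has depth $\geq d-p-1$.

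\subsection{A resolution by cores}

\subsubsection{The resolution}
Let $G=G(W)$ be the simplicial group whose $k$-simplices are the continuous $\Delta^k$-families of homeomorphisms of $W$ that are the identity on a common neighborhood of $\partial W$. It is weakly equivalent to $\Top_\partial(W)$ by Lemma \ref{lem.collar}.

Choose decreasing bases of open neighborhoods $O_j$ of $C$ and $O_j'\subset O_j\cap\bR^4_+$ of $0$ in $P$. Let $\mathcal E^j_p$ be the space of tuples $((a_0,c_0),\ldots,(a_p,c_p))$, where $0<a_0<\cdots<a_p$, each $c_i\colon O_j\to W$ is an open embedding equal to translation by $a_i\be_1$ on $O_j'$, and the sets $c_i(C)$ are disjoint. Embeddings carry the compact-open topology.

\begin{definition}
The semisimplicial simplicial set $K_\bullet(W)$ is given by $K_p(W)=\mr{colim}_j\,\mr{Sing}(\mathcal E^j_p)$. The face map $d_i$ forgets $(a_i,c_i)$.
\end{definition}

The vertices of $K_p(W)$ are thus the sets of $p+1$ disjoint cores, ordered by position. The following will be proven in Section \ref{sec.topologize}.

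\begin{proposition}\label{prop.kconn}
If $I(W)$ has depth $\geq d$, then $\|K_\bullet(W)\|$ is $\lfloor\frac d2\rfloor$-connected.
\end{proposition}

The group $G$ acts on $K_\bullet(W)$ by composition. The homotopy quotients $X_p=K_p(W)\hq G$ form a semisimplicial space augmented over $X_{-1}=BG$, and $\|X_\bullet\|\to BG$ has homotopy fiber $\|K_\bullet(W)\|$. There is a spectral sequence
\begin{equation}\label{eq.ss}
E^1_{p,q}=H_q(X_p)\Longrightarrow H_{p+q+1}(BG,\|X_\bullet\|),\qquad p\geq-1,
\end{equation}
with $d^1=\sum_i(-1)^i(d_i)_*$.

\subsubsection{The $E^1$-page and its differential}
Let $K_p^{\mr{st}}(W)\subset K_p(W)$ consist of the simplices whose positions are constantly $(1,\ldots,p+1)$, and write
\[\epsilon_W\colon K_0^{\mr{st}}(W)\hq G(W)\to BG(W)\]
for the projection.

\begin{lemma}\label{lem.e1}
\begin{enumerate}[(i)]
\item The inclusion $K_p^{\mr{st}}(W)\to K_p(W)$ is a $G$-equivariant weak equivalence.
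\item We have $K_p^{\mr{st}}(W)\cong\coprod_\sigma G/G_\sigma$, where $\sigma$ runs over representatives for the orbits of vertices. The stabilizer $G_\sigma$ is $G(W/\sigma)$.
\item For $p\geq1$, the map $d_p\colon X_p\to X_{p-1}$ is weakly equivalent to a disjoint union of maps $\epsilon_{W/\sigma}$, with $\sigma$ a set of $p$ disjoint cores.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Lambda$ be the convex set of tuples $a=(0<a_0<\cdots<a_p)$. Choose compactly supported increasing piecewise linear homeomorphisms $b_a$ of $\bR$, depending continuously on $a$ and equal to the identity for $a=(1,\ldots,p+1)$, such that near $i+1$ the map $b_a$ is the translation taking $i+1$ to $a_i$. We take the neighborhoods and supports to be locally uniform in $a$. For a bump function $\chi$ equal to $1$ near $0$, the formula
\[\beta_a(x_1,y)=(\chi(y)b_a(x_1)+(1-\chi(y))x_1,\,y)\]
defines homeomorphisms of $W$ supported in the chart. Then $(a,\sigma)\mapsto\beta_a\sigma$ is an isomorphism $\mr{Sing}(\Lambda)\times K_p^{\mr{st}}(W)\to K_p(W)$, and $\Lambda$ is contractible.

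(ii) A $k$-simplex of $K_p^{\mr{st}}(W)$ with initial vertex $\sigma$ gives a $\Delta^k$-family of open embeddings of a neighborhood of $\sigma$, equal to the identity near $\sigma\cap\partial W$. Extend it by the identity near $\partial W$. The result is a family of local homeomorphisms which are injective on the compact set $\sigma\cup\partial W$, hence on a neighborhood of it. By \IE\ the simplex is therefore of the form $\psi\cdot\sigma$ with $\psi\in G_k$. This gives the decomposition into orbits. The stabilizer consists of the families which are the identity near $\sigma\cup\partial W$, so it is $G(W/\sigma)$.

(iii) Give $W/\sigma$ a chart whose germ at $\be_1$ is the translate of the germ of the old chart at $(p+1)\be_1$. Then the preimage of the vertex $\sigma$ under $d_p\colon K_p^{\mr{st}}(W)\to K_{p-1}^{\mr{st}}(W)$ is $K_0^{\mr{st}}(W/\sigma)$. So over the orbit $G/G_\sigma$ this map is $G\times_{G_\sigma}K_0^{\mr{st}}(W/\sigma)\to G/G_\sigma$. Take homotopy quotients and use (i).
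\end{proof}

\begin{lemma}\label{lem.swap}
Let $c$ and $c'$ be disjoint cores at positions $a$ and $a+1$, and let $O$ be an open neighborhood of $c\cup c'\cup[a,a+1]\be_1$. Then there are a vertex $\psi$ of $G$ with compact support in $O$, and a 1-simplex of $K_0(W)$ from $\psi c$ to $c'$ whose cores lie in $O$ and have positions in $[a,a+1]$.
\end{lemma}

\begin{proof}
Let $P_2$ be obtained from $\bR^4_+$ by replacing both $D$ and $D+\be_1$ by $W_{1,1}$. It contains $C$ and its translate $C'$. Put $Y=C\cup C'\cup[0,1]\be_1$. The germs $c$, $c'$ and translation by $a\be_1$ combine to an open embedding of a neighborhood of $Y$ into $O$. As $P_2/Y\cong\bR^4_+$, a radial compression embeds $P_2$ in this neighborhood by a map which is the identity near $Y$. So it suffices to solve the problem for $C$ and $C'$ in $P_2$, with compact support.

Choose a compactly supported smooth isotopy $\rho_s$ of $\bR^4_+$ which is translation by $s\be_1$ near $D\cup[0,1]\be_4$, and translation by $-s\be_1+4s(1-s)\be_2$ near $D+\be_1$. Since $\rho_1$ interchanges the two balls by translations, it induces a homeomorphism $\rho$ of $P_2$, which takes the core $C$ to the core $C'$. Cutting off the vector field generating $\rho_s$ gives an isotopy $\beta_s$ with compact support in $\bR^3\times[0,\frac12)$ which agrees with $\rho_s$ near the boundary. Take $\psi=\beta_1^{-1}\rho$ and the path $s\mapsto\beta_s\psi C$.
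\end{proof}

\begin{lemma}\label{lem.d1}
The face maps $d_0,\ldots,d_p\colon X_p\to X_{p-1}$ induce the same map on homology.
\end{lemma}

\begin{proof}
A vertex $x$ of $K_{p-1}(W)$ fixed by a subgroup $G'\subset G$ determines a map $BG'\to X_{p-1}$. Its homotopy class is unchanged if $x$ is moved along a $G'$-fixed 1-simplex, or is replaced by $\psi x$ for a vertex $\psi$ of $G$ centralizing $G'$.

By Lemma \ref{lem.e1}, the homology of $X_p$ is generated by the images of $H_*(BG_\sigma)$ for vertices $\sigma=(c_0,\ldots,c_p)$ of $K^{\mr{st}}_p(W)$. Each class in $H_*(BG_\sigma)$ comes from the subgroup $G'$ of homeomorphisms that are the identity on some fixed open neighborhood $O$ of $\sigma\cup\partial W$. Apply Lemma \ref{lem.swap} to $c_i$, $c_{i+1}$ and the complement in $O$ of the other cores. We obtain $\psi$ centralizing $G'$ and a $G'$-fixed 1-simplex from $\psi\, d_{i+1}\sigma$ to $d_i\sigma$. So $d_i$ and $d_{i+1}$ agree on the given class.
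\end{proof}

\subsubsection{The induction}

\begin{proposition}\label{prop.induction}
If $I(W)$ has depth $\geq d$, then $\epsilon_W$ is surjective on $H_q$ for $2q\leq d+2$ and injective on $H_q$ for $2q\leq d$.
\end{proposition}

\begin{proof}
We use induction on $d$, for all $W$ and all charts at once. For $d\leq-3$ there is nothing to prove. For $d=-2,-1$ the claim is that $K_0(W)$ is non-empty, which holds by Proposition \ref{prop.kconn}. Let $d\geq0$ and $n=\lfloor\frac d2\rfloor$. By Proposition \ref{prop.kconn}, the spectral sequence \eqref{eq.ss} has $E^\infty_{r,q}=0$ for $r+q\leq n$.

By Lemma \ref{lem.d1}, the differential $d^1$ leaving column $p\geq0$ is zero for odd $p$ and is $(d_p)_*$ for even $p$. Thus for even $p$ the groups $E^2_{p,q}$ and $E^2_{p-1,q}$ are the kernel and cokernel of $(d_p)_*$ on $H_q$. For $p=0$ these are the kernel and cokernel of $(\epsilon_W)_*$.

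Let $p\geq2$ be even. If $\sigma$ is a set of $p$ disjoint cores, then $I(W/\sigma)$ has depth $\geq d-p$ by Lemma \ref{lem.complement}. Lemma \ref{lem.e1}(iii) and the induction hypothesis give $E^2_{p,q}=0$ for $2q\leq d-p$, and $E^2_{p-1,q}=0$ for $2q\leq d-p+2$. Since $p\geq2$, it follows that
\[E^2_{r,q}=0\qquad\text{for $r\geq1$ and $r+q\leq n+1$.}\]
Hence $E^2_{-1,q}=E^\infty_{-1,q}=0$ for $q\leq n+1$, and $E^2_{0,q}=E^\infty_{0,q}=0$ for $q\leq n$.
\end{proof}

\begin{theorem}\label{thm.general}
Let $M$ be a compact connected topological 4-manifold with non-empty boundary and good fundamental group. If $I(M_{\#1})$ has depth $\geq d$, then $t_*\colon H_*(B\Top_\partial(M))\to H_*(B\Top_\partial(M_{\#1}))$ is an isomorphism for $*\leq\frac d2$ and a surjection for $*\leq\frac{d+2}{2}$.
\end{theorem}

\begin{proof}
For $d<0$ this concerns at most $H_0$, so let $d\geq0$ and $W=M_{\#1}$. Choose the chart and a core $c$ at position $1$ in the glued-on piece, with $c$ running through the new summand, so that $W/c=M\cup(\partial M\times[0,1])$. By Proposition \ref{prop.induction} in degree $0$, the domain of $\epsilon_W$ is connected. By Lemma \ref{lem.e1}(ii), $\epsilon_W$ is therefore weakly equivalent to $BG(W/c)\to BG(W)$. On singular simplicial groups $t$ factors as
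\[\Top_\partial(M)\to G(W/c)\to G(W)\to\Top_\partial(W),\]
and the outer maps are weak equivalences by Lemma \ref{lem.collar}. Now apply Proposition \ref{prop.induction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The module $I(M_{\#g+1})$ contains $g+1$ orthogonal hyperbolic pairs, so it has depth $\geq g-2$ by Proposition \ref{prop.alg} below. Apply Theorem \ref{thm.general} to $M_{\#g}$.
\end{proof}

\subsection{Connectivity of the complex of cores}

We first bound the depth of quadratic modules over $\bZ$. We then lift connectivity from $\Kalg$ to a simplicial complex of cores, and finally pass from that complex to $K_\bullet(W)$. The first two steps use the following lemma, in which $\mr{Star}$ denotes the closed star.

\begin{lemma}\label{lem.push}
Let $\phi\colon A\to X$ be a map of simplicial complexes with $\dim A\leq n$. Suppose that for each $p$-simplex $\sigma$ of $A$ we are given an $(n-p-1)$-connected subcomplex $L_\sigma\subset\mr{Star}_X(\phi(\sigma))$, with $L_{\sigma'}\subset L_\sigma$ whenever $\sigma\subset\sigma'$. Then $\phi$ is homotopic to a map into $\bigcup_\sigma L_\sigma$.
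\end{lemma}

\begin{proof}
Let $\sigma^*$ be the subcomplex of the barycentric subdivision of $A$ spanned by the barycenters of the simplices containing $\sigma$. It is the cone on $\bigcup_{\sigma'\supsetneq\sigma}(\sigma')^*$, which has dimension at most $n-p-1$. By downward induction on $p$ we can therefore define a map $\phi'$ on $A$ with $\phi'(\sigma^*)\subset L_\sigma$ for all $\sigma$. Both $\phi$ and $\phi'$ send $\sigma^*$ into the contractible complex $\mr{Star}_X(\phi(\sigma))$, and these stars shrink as $\sigma$ grows. A second downward induction gives a homotopy from $\phi$ to $\phi'$.
\end{proof}

\subsubsection{Quadratic modules over the integers}
Here $\pi$ is trivial. We say that $Q$ has \emph{genus $\geq g$} if it contains $g$ pairwise orthogonal hyperbolic pairs. We follow the proof of \cite[Theorem 3.2]{grw1}, which gives $\lfloor\frac{g-4}{2}\rfloor$-connectivity. Part (ii) of the next lemma lets the induction begin one step earlier.

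\begin{lemma}\label{lem.genus}
Suppose that $Q$ has genus $\geq g$.
\begin{enumerate}[(i)]
\item The kernel of any homomorphism $Q\to\bZ$ has genus $\geq g-1$.
\item If $\tau$ is a $p$-simplex of $\Kalg(Q)$, then $\tau^\perp$ has genus $\geq g-p-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $H^{\oplus g}\subset Q$ the homomorphism is $\lambda(v,-)$ for some $v\in H^{\oplus g}$. It suffices to move $v$ into the first summand by an isometry, and by induction it suffices to do so for $g=2$. Identify $H^{\oplus2}$ with the integral $2\times2$ matrices, with $\mu=\det$ and the diagonal matrices as first summand. Then $SL_2(\bZ)\times SL_2(\bZ)$ acts by isometries, and every orbit contains a diagonal matrix.

(ii) It suffices to treat a vertex $h=(e,f)$. By (i), $e^\perp=h^\perp\oplus\bZ e$ has genus $\geq g-1$. The projection $e^\perp\to h^\perp$ preserves $\lambda$, so the same holds for $h^\perp$.
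\end{proof}

\begin{proposition}\label{prop.alg}
A quadratic module over $\bZ$ of genus $\geq g$ has depth $\geq g-3$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem.genus}(ii) it suffices to show that $\Kalg(Q)$ is $n$-connected for $n=\lfloor\frac{g-3}{2}\rfloor$. We use induction on $g$, the cases $g\leq2$ being clear. Fix a vertex $h=(e,f)$. Note that by induction a module of genus $\geq g-p-2$, with $p\geq0$, has an $(n-p-1)$-connected complex.

For a $p$-simplex $\sigma$ of $\Kalg(Q)$, the module $\sigma^\perp\cap e^\perp$ has genus $\geq g-p-2$. By Lemma \ref{lem.push} with $L_\sigma=\Kalg(\sigma^\perp\cap e^\perp)$, the $n$-skeleton of $\Kalg(Q)$ can be deformed into $\Kalg(e^\perp)$, and hence into its $n$-skeleton.

A $p$-simplex $\sigma$ of $\Kalg(e^\perp)$ projects to a $p$-simplex of $\Kalg(h^\perp)$, whose orthogonal complement in $h^\perp$ is $\sigma^\perp\cap h^\perp$. So this module also has genus $\geq g-p-2$. By Lemma \ref{lem.push} with $L_\sigma=\Kalg(\sigma^\perp\cap h^\perp)$, we can deform further into $\Kalg(h^\perp)$. This lies in the star of $h$, which is contractible.
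\end{proof}

\subsubsection{From algebra to topology}\label{sec.lift}
We return to an arbitrary good group $\pi$. For the sake of the induction we vary both the part of $W$ in which cores may lie and the classes that they may represent.

\begin{definition}
Let $U\subset W$ be open and let $Q\subset I(W)$ be a submodule. The simplicial complex $K_\circ(U,Q)$ has as vertices the cores $c\subset U$ with $[c]$ in $Q$, and as simplices the finite non-empty sets of pairwise disjoint cores.

The pair $(U,Q)$ is \emph{admissible} if $U$ is connected and meets $\ell$, the map $\pi_1(U)\to\pi$ is an isomorphism, and $Q$ lies in the image of $\pi_2(U)\to\pi_2(W)$. Here any point of $U\cap\ell$ may serve as base point.
\end{definition}

For an admissible pair, $\pi_2(U)\to\pi_2(W)$ preserves $w_2$, $\lambda$ and $\mu$. Our goal is the following.

\begin{theorem}\label{thm.conn}
If $(U,Q)$ is admissible and $Q$ has depth $\geq d$, then $K_\circ(U,Q)$ is $\lfloor\frac d2\rfloor$-connected.
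\end{theorem}

We begin with the only step that applies \HE.

\begin{lemma}\label{lem.realize}
Let $(U,Q)$ be admissible, let $h$ be a hyperbolic pair in $Q$, and let $a\be_1\in U\cap\ell$. Then there is a core $c\subset U$ at position $a$ with $[c]=h$.
\end{lemma}

\begin{proof}
Any lift of $h$ to $\pi_2(U,a\be_1)$ is again a hyperbolic pair. By \HE\ we can write $U=U'\#(S^2\times S^2)$, so that the lift is represented by the two spheres of the summand, joined to $a\be_1$ by some path. Let $j_1\colon D\to U'$ be the disc along which the sum is formed. Choose an open embedding $j\colon\bR^4_+\to U'$ onto a small neighborhood of $a\be_1$, equal to translation by $a\be_1$ near $0$. The two spheres have intersection number $+1$, so the orientations of $j|_D$ and $j_1$ agree along the path. By \DT\ there is an isotopy of $U'$, compactly supported in the interior, which carries $j|_D$ to $j_1$ along the path. Composing $j$ with the end of this isotopy and replacing $D$ by $W_{1,1}$ gives an open embedding $P\to U$. Its germ is the required core.
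\end{proof}

We call two cores \emph{transverse} if they meet only in finitely many transverse intersection points of their spheres, none of which is a wedge point. By a \emph{meridian} of a set of cores we mean any element of the fundamental group of the complement given by a small normal circle to one of their spheres, with any orientation and any path to the base point.

\begin{lemma}\label{lem.casson}
Let $(U,Q)$ be admissible and let $\sigma$ be a simplex of $K_\circ(U,Q)$. Let $c\subset U$ be a core which is transverse to the cores of $\sigma$, with $[c]$ orthogonal to their classes. Put $V=U\setminus(\sigma\cup c)$ and $\Gamma=\ker(\pi_1(V)\to\pi)$.
\begin{enumerate}[(i)]
\item The subgroup $\Gamma$ is the normal closure in $\pi_1(V)$ of finitely many commutators $[x,y]$, with $x$ a meridian of $\sigma$ and $y$ a meridian of $c$.
\item If $\Gamma$ is trivial, then $(V,Q\cap\sigma^\perp\cap c^\perp)$ is admissible.
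\end{enumerate}
\end{lemma}

\begin{proof}
We have removed a subset of codimension $2$, so $V$ is connected and $\pi_1(V)\to\pi$ is onto. By Lemma \ref{lem.complement}, both $U\setminus\sigma$ and $U\setminus c$ have fundamental group $\pi$. One obtains $V$ from $U\setminus\sigma$ by removing an arc and two connected locally flat surfaces. Hence $\Gamma$ is generated by the meridians of $c$, and is the normal closure of two of them. In the same way, starting from $U\setminus c$, we see that $\Gamma$ is generated by the meridians of $\sigma$.

Let $\tilde U$ be the universal cover of $U\setminus\partial W$, and let $\tilde V$ and $\tilde\Sigma$ be the preimages of $V$ and $\sigma\cup c$. Let $s_1,\ldots,s_m$ be the spheres of $\sigma\cup c$. The closed subset $\tilde\Sigma$ is obtained from the disjoint union of the lifts of these spheres by identifying points and attaching arcs. So duality gives $H_2(\tilde U,\tilde V)\cong H^2_c(\tilde\Sigma)\cong R^m$, and the exact sequence of the pair becomes
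\[H_2(\tilde V)\longrightarrow\pi_2(U)\xrightarrow{\ (\lambda(s_i,-))_i\ }R^m\longrightarrow H_1(\tilde V)\longrightarrow0.\]
The $s_i$ form pairwise orthogonal hyperbolic pairs, so the middle map is onto. Thus $\Gamma=\pi_1(\tilde V)$ is perfect.

The quotient of $\Gamma$ by all commutators $[x,y]$ as in (i) is abelian, since both the $x$'s and the $y$'s generate $\Gamma$. It is therefore trivial. Finitely many of these commutators suffice to kill the two meridians that normally generate $\Gamma$, which proves (i).

If $\Gamma$ is trivial, then $H_2(\tilde V)=\pi_2(V)$. An element of $Q\cap\sigma^\perp\cap c^\perp$ lifts to $\pi_2(U)$, and the lift is orthogonal to all $s_i$. By exactness it comes from $\pi_2(V)$. Finally $V$ meets $\ell$, as only finitely many points were removed from the non-empty open subset $U\cap\ell$ of $\ell$.
\end{proof}

We now set up the proof of Theorem \ref{thm.conn}, by induction on $d$ for all admissible pairs at once. For $d\leq-3$ there is nothing to prove, and the cases $d=-2,-1$ follow from Lemma \ref{lem.realize}. \emph{For the rest of Section \ref{sec.lift} we fix $d\geq0$, put $n=\lfloor\frac d2\rfloor$, and assume the theorem for all smaller values of $d$.} We also fix an admissible pair $(U,Q)$ with $Q$ of depth $\geq d$, and write $X=K_\circ(U,Q)$.

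Let $A$ be a finite simplicial complex and let $\phi\colon A\to X$ be a simplicial map that is injective on each simplex. For a vertex $v$ of $A$, let $Z_v\subset U$ be the union of the cores $\phi(w)$ with $w$ adjacent to $v$. It is compact and disjoint from $\phi(v)$. A \emph{move at $v$} replaces $\phi(v)$ by $\psi_1\phi(v)$, where $(\psi_s)_{s\in[0,1]}$ is an isotopy of $U$ with compact support in $U\setminus(\partial W\cup Z_v)$, and leaves the other vertices alone. The result is again simplicial and injective on simplices, and the position and class of $\phi(v)$ are unchanged.

\begin{lemma}\label{lem.move}
If $\dim A\leq n$, then a move does not change the homotopy class of $\phi\colon A\to X$.
\end{lemma}

\begin{proof}
Choose a standard neighborhood $T$ of $\phi(v)$ in $U\setminus Z_v$, so small that it does not contain $U\cap\ell$. If $|s-s'|$ is sufficiently small, then both $\psi_s\phi(v)$ and $\psi_{s'}\phi(v)$ lie in $\psi_s(T)$. It suffices to compare the maps obtained from two such parameters.

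The pair $(U\setminus\psi_s(T),\,Q\cap\phi(v)^\perp)$ is admissible by Lemma \ref{lem.complement}, and its module has depth $\geq d-1$. By the induction hypothesis its complex of cores $L\subset X$ is $(n-1)$-connected. It lies in the links of both $\psi_s\phi(v)$ and $\psi_{s'}\phi(v)$, and it contains the image of $\mr{Link}_A(v)$. That link has dimension at most $n-1$, so the restriction of $\phi$ to it extends to a map $\mr{Star}_A(v)\to L$. On $\mr{Star}_A(v)$, each of our two maps is homotopic to this extension relative to the link, because the join of $L$ with a vertex is contractible.
\end{proof}

For a simplex $\tau$ of $\Kalg(Q)$, let $X_\tau=K_\circ(U,Q\cap\tau^\perp)$ be the subcomplex of cores \emph{algebraically} orthogonal to $\tau$. The next proposition is the main geometric step.

\begin{proposition}\label{prop.null}
Let $h$ be a vertex of $\Kalg(Q)$ and let $A\subset X_h$ be a finite subcomplex of dimension at most $n$. Then the inclusion $\phi\colon A\to X$ is nullhomotopic.
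\end{proposition}

\begin{proof}
By Lemma \ref{lem.realize} there is a core $c\subset U$ with $[c]=h$ whose position differs from those of all vertices of $A$. We keep $c$ fixed and modify $\phi$ by moves, which is allowed by Lemma \ref{lem.move}.

\emph{Step 1: transversality.} By Corollary \ref{cor.tt}, one move at each vertex $v$ makes all cores $\phi(v)$ transverse to $c$. We do not ask them to be transverse to each other. For each simplex $\sigma$ of $A$ the cores of $\phi(\sigma)$ are disjoint, so Lemma \ref{lem.casson} applies to
\[V_\sigma=U\setminus(\phi(\sigma)\cup c),\qquad\Gamma_\sigma=\ker(\pi_1(V_\sigma)\to\pi).\]

\emph{Step 2: finger moves.} We arrange that all $\Gamma_\sigma$ are trivial. Fix $\sigma$, and let $[x,y]$ be one of the finitely many commutators provided by Lemma \ref{lem.casson}(i). Say that $x$ is a meridian of the sphere $S$ of $\phi(v)$, where $v\in\sigma$, and that $y$ is a meridian of the sphere $S'$ of $c$. Their paths to the base point combine to a path $\alpha$ from $S$ to $S'$ with interior in $V_\sigma$. The set $Z_v$ misses $S$ and meets $S'$ in finitely many points, so we may assume that the endpoints of $\alpha$ avoid it. It is a finite union of cores, each of codimension $2$, and being disjoint from a core is an open condition. So we can push $\alpha$ off these cores one after another by small homotopies, and then make it a locally flat embedded arc.

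The finger move of $S$ across $S'$ along $\alpha$ is supported near $\alpha$. It is therefore a move at $v$, and it keeps $\phi(v)$ transverse to $c$. By \FM\ it replaces $\pi_1(V_\sigma)$ by its quotient by $[x,y]$, and takes meridians to meridians. Now consider any other simplex $\sigma'$ of $A$. If $v\notin\sigma'$, then $V_{\sigma'}$ is unchanged. If $v\in\sigma'$, then the other cores of $\phi(\sigma')$ lie in $Z_v$ and so miss $\alpha$. In this case \FM\ shows that $\Gamma_{\sigma'}$ is replaced by a quotient.

Thus finitely many moves make $\Gamma_\sigma$ trivial, and every $\Gamma_{\sigma'}$ that was already trivial remains so. As $A$ is finite, we can treat all its simplices in turn.

\emph{Step 3: pushing into the star of $c$.} For a $p$-simplex $\sigma$ of $A$ put
\[L_\sigma=K_\circ(V_\sigma,\ Q\cap\phi(\sigma)^\perp\cap h^\perp).\]
This pair is admissible by Lemma \ref{lem.casson}(ii). The pair $h$ and the classes of $\phi(\sigma)$ form a $(p+1)$-simplex of $\Kalg(Q)$, so the module has depth $\geq d-p-2$. Since $\lfloor\frac{d-p-2}{2}\rfloor\geq n-p-1$, the induction hypothesis shows that $L_\sigma$ is $(n-p-1)$-connected. It lies in the links of both $\phi(\sigma)$ and $c$, and $L_{\sigma'}\subset L_\sigma$ for $\sigma\subset\sigma'$. By Lemma \ref{lem.push}, $\phi$ is homotopic to a map into the contractible complex $\mr{Star}_X(c)$.
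\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.conn}]
Write $Y=\Kalg(Q)$, and for a simplex $\sigma$ of $X$ put $Y_\sigma=\Kalg(Q\cap\sigma^\perp)$. Then $\sigma$ lies in $X_\tau$ if and only if $\tau$ lies in $Y_\sigma$. Let $Z\subset X\times Y$ be the CW complex formed by the cells $\sigma\times\tau$ for all such pairs. The depth of $Q$ and the induction hypothesis give the following:
\begin{enumerate}[(a)]
\item $Y$ is $n$-connected.
\item For a $p$-simplex $\sigma$, the complex $Y_\sigma$ is $\lfloor\frac{d-p-1}{2}\rfloor$-connected, hence $(n-p-1)$-connected.
\item For a $q$-simplex $\tau$ with $q\geq1$, the complex $X_\tau$ is $\lfloor\frac{d-q-1}{2}\rfloor$-connected, hence $(n-q)$-connected.
\end{enumerate}

Consider $\bar Z=\bigcup_\tau\mr{Cone}(X_\tau)\times\tau\subset\mr{Cone}(X)\times Y$. It deformation retracts to $Y$, by a retraction which restricts to the projection on $Z$. It is built from $Z$ by attaching the pairs $(\mr{Cone}(X_\tau),X_\tau)\times(\tau,\partial\tau)$ in order of increasing $q=\dim\tau$. If $X_\tau$ is $m$-connected, this pair is $(m+q+1)$-connected. Let
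\[Z'=Z\cup\bigcup_h\mr{Cone}(X_h)\times\{h\}\]
be the result of attaching those with $q=0$. By (c) the pair $(\bar Z,Z')$ is $(n+1)$-connected, so $Z'$ is $n$-connected by (a). The same construction with the roles of $X$ and $Y$ exchanged shows, using (b), that the projection $Z\to X$ is $n$-connected.

Now let $S^k\to X$ be a map with $k\leq n$. Up to homotopy it lifts to a cellular map to $Z$, and the lift has a cellular nullhomotopy in $Z'$. By compactness this nullhomotopy lies in the union of $Z$ and finitely many cones $\mr{Cone}(A_h)\times\{h\}$, where $A_h\subset X_h$ is a finite subcomplex of dimension at most $n$. By Proposition \ref{prop.null} the projection $Z\to X$ extends over these cones. Hence the given map is nullhomotopic.
\end{proof}

\subsubsection{Topologizing the cores}\label{sec.topologize}
We use two results from \cite[Section 2]{grw1}. Firstly, a map of semisimplicial spaces which is $(n-p)$-connected on $p$-simplices has $n$-connected realization. Secondly, let $\mathcal E$ be a Hausdorff space, $Y_\bullet$ a semisimplicial set, and $\mathcal D_\bullet\subset\mathcal E\times Y_\bullet$ a degreewise open semisimplicial subspace. If the fiber of $\mathcal D_\bullet$ over each point of $\mathcal E$ has $m$-connected realization, then $\|\mathcal D_\bullet\|\to\mathcal E$ is $(m+1)$-connected.

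\begin{proof}[Proof of Proposition \ref{prop.kconn}]
Put $n=\lfloor\frac d2\rfloor$, and let $K^\delta_\bullet\subset K_\bullet(W)$ be the semisimplicial set of vertices. Disjoint cores have distinct positions, so $\|K^\delta_\bullet\|\cong K_\circ(W,I(W))$. This is $n$-connected by Theorem \ref{thm.conn}.

Let $\mathcal D^j_{p,q}\subset\mathcal E^j_p\times K^\delta_q$ consist of the pairs $(\sigma,\sigma')$ such that the cores of $\sigma'$ are disjoint from those of $\sigma$ and have larger positions. This is an open condition. If $a_p$ is the last position of $\sigma$, the fiber of $\mathcal D^j_{p,\bullet}$ over $\sigma$ has realization
\[K_\circ\big(W\setminus(\sigma\cup[0,a_p]\be_1),\ \sigma^\perp\big).\]
Removing part of the boundary does not affect homotopy groups, so this pair is admissible by Lemma \ref{lem.complement}. Its module has depth $\geq d-p-1$. By Theorem \ref{thm.conn} the fiber is $(n-p-1)$-connected, and hence $\|\mathcal D^j_{p,\bullet}\|\to\mathcal E^j_p$ is $(n-p)$-connected.

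Put $K_{p,q}=\mr{colim}_j\,\mr{Sing}(\mathcal D^j_{p,q})$. Passing to the colimit, $\|K_{p,\bullet}\|\to K_p(W)$ is $(n-p)$-connected, so $\|K_{\bullet,\bullet}\|\to\|K_\bullet(W)\|$ is $n$-connected. Concatenation includes $K_{p,q}$ into $K_{p+q+1}(W)$. The straight lines in $\Delta^{p+q+1}=\Delta^p*\Delta^q$ then give a homotopy from this $n$-connected map to the composite $\|K_{\bullet,\bullet}\|\to\|K^\delta_\bullet\|\to\|K_\bullet(W)\|$. The middle space is $n$-connected, and hence so is $\|K_\bullet(W)\|$.
\end{proof}

\section{Input from the theory of topological 4-manifolds}\label{sec.input}

The results in this section are known. We state them in the form in which they were used above.

\subsection{Isotopy extension and collars}
The following holds in all dimensions, see \cite[Theorem 5.1]{ek} and \cite[Theorem 6.5]{siebenmann}.

\begin{theorem}[Edwards--Kirby, Siebenmann]\label{thm.ie}
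Let $A$ be a compact subset of a topological manifold $W$. Let $(\varphi_s)_{s\in\Delta^k}$ be a continuous family of open embeddings of a neighborhood of $A$ into $W$, equal to the inclusion at the initial vertex. Then there is a continuous family of homeomorphisms $\psi_s$ of $W$, equal to the identity at the initial vertex, which agrees with $\varphi_s$ on a neighborhood of $A$ independent of $s$.
\end{theorem}

\begin{lemma}\label{lem.collar}
For a compact manifold $M$, the inclusion of $G(M)$ into the singular simplicial group of $\Top_\partial(M)$ is a weak equivalence. So is the map $\Top_\partial(M)\to\Top_\partial(M\cup(\partial M\times[0,1]))$ extending by the identity.
\end{lemma}

\begin{proof}
A collar of $\partial M$ gives homeomorphisms $M\cup(\partial M\times[0,s])\cong M$, continuous in $s\in[0,1]$ and starting at the identity. Extending by the identity and conjugating by these gives a homotopy from the identity of $\Top_\partial(M)$ to the second map, once its target is identified with $\Top_\partial(M)$. This homotopy preserves $G(M)$ and ends in it.
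\end{proof}

\subsection{Transversality}
The next theorem is from \cite{quinntrans} and \cite[Section 9.5]{fq}.

\begin{theorem}[Quinn]\label{thm.tt}
Let $\Sigma$ and $\Sigma'$ be locally flat submanifolds of a 4-manifold without boundary, both closed as subsets. Then there is an ambient isotopy, supported in any given neighborhood of $\Sigma\cap\Sigma'$, which takes $\Sigma'$ to a submanifold transverse to $\Sigma$.
\end{theorem}

\begin{corollary}\label{cor.tt}
Let $c$ and $c'$ be cores at different positions, and let $O\subset W\setminus\partial W$ be an open neighborhood of $c\cap c'$. Then an isotopy with compact support in $O$ takes $c'$ to a core transverse to $c$.
\end{corollary}

\begin{proof}
Cores are nowhere dense, so after a small isotopy in $O$ the wedge point of each core is not on the other. In the complement of the two wedge points, each core is a disjoint union of two surfaces and an arc, all locally flat and closed. The intersections of a piece of $c$ with a piece of $c'$ are pairwise disjoint compact subsets of $O$. Apply Theorem \ref{thm.tt} in disjoint relatively compact neighborhoods of these. For dimension reasons, an arc transverse to a surface or to another arc is disjoint from it.
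\end{proof}

\subsection{Discs and connected summands}
The following is the usual consequence of Quinn's annulus theorem \cite{quinnends}, \cite[Section 8.1]{fq}. One first pushes the center of the disc along the path, and then compares the two discs inside a chart.

\begin{theorem}[Quinn]\label{thm.dt}
Let $j_0$ and $j_1$ be locally flat embeddings of $D^4$ into the interior of a 4-manifold $U$. Let $\alpha$ be a path from $j_0(0)$ to $j_1(0)$ along which their orientations agree. Then there is an isotopy $\psi_s$, compactly supported in the interior of $U$, such that $\psi_1j_0=j_1$ and the track of $j_0(0)$ is homotopic to $\alpha$.
\end{theorem}

The next theorem is a consequence of the disc embedding theorem \cite{freedman,fq}. In this form it is the hyperbolic embedding theorem of \cite[Section 2.1]{prt}. The manifold may be non-compact or non-orientable, and may have boundary. Virtually polycyclic groups, and in particular the trivial group, are good \cite{fq}.

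\begin{theorem}[Freedman, Freedman--Quinn]\label{thm.he}
Let $U$ be a connected topological 4-manifold with good fundamental group, and let $(e,f)$ be a hyperbolic pair in $\pi_2(U)$. Then there is a homeomorphism $U\cong U'\#(S^2\times S^2)$ taking $e$ and $f$ to the classes of $S^2\times\{*\}$ and $\{*\}\times S^2$.
\end{theorem}

\subsection{Finger moves}
Let $\Sigma$ be a closed subset of a 4-manifold $U$ which is a union of locally flat surfaces and arcs, meeting in finitely many singular points. Let $\alpha$ be a locally flat arc which joins non-singular points of two of the surfaces, $S$ and $S'$, and is otherwise disjoint from $\Sigma$. The \emph{finger move} along $\alpha$ pushes a small disc of $S$ along $\alpha$ and across $S'$, creating two transverse intersection points \cite[Section 1.5]{fq}. The new copy of $S$ is the image of the old one under an ambient isotopy supported in an arbitrarily small neighborhood of $\alpha$. The arc has a standard neighborhood by \cite[Section 9.3]{fq}, so the construction and the following computation from \cite[Lecture I]{casson} are the same as in the smooth case.

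\begin{lemma}[Casson]\label{lem.fm}
Let $\Sigma'$ be the result of the finger move, and let $x$ and $y$ be meridians of $S$ and $S'$ at the ends of $\alpha$, based along $\alpha$. Then $\pi_1(U\setminus\Sigma')$ is the quotient of $\pi_1(U\setminus\Sigma)$ by the normal closure of $[x,y]$. The quotient map takes meridians to meridians and is compatible with the maps to $\pi_1(U)$.
\end{lemma}

\section{Extensions and applications}\label{sec.ext}

\subsection{Other fundamental groups}
In Theorem \ref{thm.general} the fundamental group need only be good, so it remains to bound the depth. Write $\mr{usr}(R)$ for the unitary stable rank of $R=\bZ[\pi]$ \cite{mvdk}, taken with our involution and with form parameter $\{r-\bar r\}$. If $\pi$ is virtually polycyclic of Hirsch length $h$, then $R$ has absolute stable rank at most $h+2$ \cite[Theorem 7.3]{cs}, and hence $\mr{usr}(R)\leq h+3$ \cite{mkv,mvdk}.

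\begin{atheorem}\label{thm.ext}
Let $M$ be a compact connected topological 4-manifold with non-empty boundary and virtually polycyclic fundamental group $\pi$, and put $u=\mr{usr}(\bZ[\pi])$. Then
\[t_*\colon H_*(B\Top_\partial(M_{\#g}))\to H_*(B\Top_\partial(M_{\#g+1}))\]
is an isomorphism for $*\leq\frac{g-u-2}{2}$ and a surjection for $*\leq\frac{g-u}{2}$.
\end{atheorem}

\begin{proof}
Suppose that $Q$ contains $m$ pairwise orthogonal hyperbolic pairs. By \cite[Theorem 3.4]{friedrich}, the poset of non-empty sequences of pairwise orthogonal hyperbolic pairs in $Q$ is $\lfloor\frac{m-u-3}{2}\rfloor$-connected, and the subposet of those orthogonal to a given sequence of length $k$ is $\lfloor\frac{m-u-k-3}{2}\rfloor$-connected. Choosing a total order on the vertices exhibits $\Kalg(Q)$ and its links as retracts of the realizations of these posets. So $Q$ has depth $\geq m-u-3$. In particular $I(M_{\#g+1})$ has depth $\geq g-u-2$, and Theorem \ref{thm.general} applies.
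\end{proof}

\subsection{Application to the discrete topology}
Let $\Top^\delta(M;\partial)$ be the discrete group of homeomorphisms that are the identity near $\partial M$. As in \cite{kupers}, we use the theorem of Mather and Thurston in the form proven by McDuff \cite{mcduff}: for the interior of a compact smooth manifold, the group of compactly supported homeomorphisms has the same homology as its classifying space as a topological group.

\begin{corollary}\label{cor.disc}
Theorems \ref{thm.main} and \ref{thm.ext} hold with $\Top^\delta(-;\partial)$ in place of $\Top_\partial(-)$.
\end{corollary}

\begin{proof}
Let $W=M_{\#g}$. Its interior is connected and non-compact, so admits a smooth structure \cite[Section 8.2]{fq}. It is thus an increasing union of interiors of compact smooth manifolds. Both $G(W)$ and its group of vertices $\Top^\delta(W;\partial)$ are the unions of the subgroups compactly supported in these. By McDuff's theorem, $B\Top^\delta(W;\partial)\to BG(W)$ is a homology equivalence. It commutes with stabilization, so Lemma \ref{lem.collar} finishes the proof.
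\end{proof}

The analogous statement for discrete groups of diffeomorphisms is false \cite{konnolin}.

\subsection{Application to other summands}
For a closed oriented 4-manifold $N$, gluing on $(\partial M\times[0,1])\#N$ defines a map $t_N$ in the same way as $t$.

\begin{corollary}\label{cor.spin}
Let $M$ be as in Theorem \ref{thm.main} and let $N$ be a closed 1-connected spin topological 4-manifold. Then $t_N$ induces an isomorphism $H_*(B\Top_\partial(M_{\#g}))\to H_*(B\Top_\partial(M_{\#g}\#N))$ for $*\leq\frac{g-2}{2}$.
\end{corollary}

\begin{proof}
Let $\bar N$ be $N$ with the opposite orientation. The intersection form of $N\#\bar N$ is even of signature zero, so this manifold is a connected sum of copies of $S^2\times S^2$ \cite{freedman}. Glue on $N$, then $\bar N$, then $N$ again. The composite of the first two maps and the composite of the last two are iterated stabilization maps, and so are isomorphisms in the stated range by Theorem \ref{thm.main}. Hence the middle map is an isomorphism in this range, and therefore so is the first.
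\end{proof}

\subsection{Application to characteristic classes}
Filling in a disc turns the universal bundle over $B\Top_\partial(W_{g,1})$ into an oriented bundle with closed fibers. Its vertical tangent microbundle has an Euler class $e$ and a rational Pontryagin class $p_1$. Integrating $e^ip_1^j$ along the fibers gives the Miller--Morita--Mumford class $\kappa_{i,j}$ of degree $4(i+j-1)$ \cite{erw}. For $i+j\geq2$ these classes are preserved by $t^*$, since the added piece of the bundle is trivial.

\begin{corollary}\label{cor.kappa}
The map $\bQ[\kappa_{i,j}\mid i+j\geq2]\to H^*(B\Top_\partial(W_{g,1});\bQ)$ is injective in degrees $*\leq\frac g2$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm.main}, a polynomial of degree at most $\frac g2$ in the kernel also vanishes on $B\Top_\partial(W_{g',1})$ for every $g'\geq g$. It then vanishes on all $B\Diff_\partial(W_{g',1})$. The computation of the stable homology of diffeomorphism groups in \cite{grw2} is valid in dimension $4$, and identifies $\lim_{g'}H^*(B\Diff_\partial(W_{g',1});\bQ)$ with the cohomology of $\Omega^\infty_0MT\mr{Spin}(4)$. This is the polynomial ring on the $\kappa_{i,j}$ with $i+j\geq2$, so the polynomial is zero.
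\end{proof}

\end{document}
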